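\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ad}{\mathrm{ad}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}
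\title{Class groups and the classification of\\ Chern--Simons theories by $H^4(BG,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Chern--Simons theories with compact gauge group are not closed under gauging.
Gauge a dihedral symmetry of order $2q$ of $\Z/p$ gauge theory, where $p\equiv1$ mod $q$ and $q\ge5$ are primes.
The result comes from a pair $(G,k)$ if and only if the primes above $p$ are squares in the class group of $\Q(\zeta_q+\zeta_q^{-1})$.
It comes from an orbifold of a chiral WZW model if and only if they are squares in the narrow class group.
We also find Chern--Simons theories that are not realized by any orbifold of any chiral WZW model.
One of them has gauge group $U(1)^{40}\rtimes\Z/55$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Disconnected gauge groups}

Henriques \cite{H} classified chiral WZW models by pairs $(G,k)$, with $G$ compact and connected and $k\in H^4_+(BG,\Z)$.
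He then asked what the model should be when $G$ is disconnected.

Two expectations surround that question.
The first goes back to Moore and Seiberg \cite{MS}, and is stated as a conjecture in \cite{HRW}: every unitary modular category should be the Chern--Simons theory \cite{Wi,DW} of some compact Lie group $G$ at some level $k\in H^4(BG,\Z)$.
Disconnected groups are there to account for orbifolds.
The second expectation is that each of these theories has a chiral algebra which is built from WZW models.
When $G$ is a torus this is true whatever the signature of $k$, because every discriminant form comes from a positive definite lattice \cite{Ni}.

We show that both expectations fail, already for gaugings of abelian theories, and that the failure is measured by class groups.

To rule out \emph{all} pairs $(G,k)$, we work with a deliberately generous definition.
Write $\cC(\g,k)$ for the modular category of a simple Lie algebra at level $k>0$, and $\cC(\g,-k)$ for its reverse.
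Write $\cC(A)$ for the pointed modular category of a finite abelian group $A$ with a non-degenerate quadratic form.

\begin{definition}\label{def:datum}
A ``Chern--Simons datum'' consists of:
\begin{enumerate}
\item simple Lie algebras $\g_1,\ldots,\g_r$ with non-zero integers $k_i$, and an even non-degenerate lattice $L$ of any signature, which together give
\[
\cP:=\cC(\g_1,k_1)\boxtimes\ldots\boxtimes\cC(\g_r,k_r)\boxtimes\cC(L^*/L);
\]
\item a group $Z$ of invertible objects of $\cP$ with trivial twists;
\item a finite group $F$, acting on $L$ by isometries and on $\bigoplus\g_i$ by level-preserving outer automorphisms, in such a way that $Z$ is invariant.
\end{enumerate}
The datum is ``split'' if $L\otimes\Q$ is the orthogonal sum of a positive definite and a negative definite $F$-invariant subspace (either of which may be zero).
\end{definition}

Let $\cP_Z\subset\cP$ be the centralizer of $Z$, and let $\Phi:\cP_Z\to\cP/Z$ be the de-equivariantization functor onto the modular category of local modules.
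Recall that a \emph{gauging} of a modular category $\cB$ by $F$ is the equivariantization of a faithfully graded $F$-crossed braided extension of $\cB$ \cite{CGPW}.

\begin{definition}\label{def:CS}
A ``Chern--Simons category'' is a gauging of $\cP/Z$ by $F$, for some Chern--Simons datum, and for some action of $F$ on $\cP/Z$ that makes $\Phi$ equivariant on Grothendieck rings.
\end{definition}

A compact Lie group with a non-degenerate level has such a datum, with $F=\pi_0(G)$.
Positive levels have split data, and so do the levels that describe cosets.
This is explained in Section~\ref{sec:CS}.

\subsection{The main results}\label{sec:results}

Let $n>1$ be prime to $6$, let $\zeta=e^{2\pi i/n}$, and let $K=\Q(\zeta+\zeta^{-1})$.
A prime $p\equiv\pm1$ mod $n$ splits completely in $K$.
Pick a prime $\p$ of $K$ above it, so that $\cO_K/\p=\F_p$, and pick $t\in\F_p^\times$. Set
\begin{equation}\label{eq:A}
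A:=\Z[\zeta]/\p\Z[\zeta],\qquad\text{with quadratic form}\quad v\mapsto t\,v\bar v/p\,\in\,\Q/\Z.
\end{equation}
Multiplication by $\zeta$ and complex conjugation are isometries of $A$. We call them $x$ and $s$.

When $p\equiv1$ mod $n$, the form is a hyperbolic plane and $\cC(A)$ is $\Z/p$ gauge theory.
The symmetry $x$ is then an automorphism of the gauge group $\Z/p$, and $s$ is an electric--magnetic duality.

\begin{theorem}\label{thm:dihedral}
Let $n=q\ge5$ be prime and let $p\equiv1$ mod $q$.
Let $\cC$ be any gauging of $\cC(A)$ by the dihedral group $D=\langle x,s\rangle$.

{\rm(a)} $\cC$ is a Chern--Simons category if and only if $\p$ is a square in the class group $\Cl(K)$.
In that case, the gauge group may be taken to be $T\rtimes D$, with $T$ a torus.

{\rm(b)} The following are equivalent:
\begin{enumerate}
\item[\rm(i)] $\p$ is a square in the narrow class group $\Cl^+(K)$;
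\item[\rm(ii)] $\cC$ is a Chern--Simons category with a split datum;
\item[\rm(iii)] $\cC\simeq\Rep(V^F)$ for a chiral WZW model $V$ and a finite group $F$ of automorphisms;
\item[\rm(iv)] $\cC\simeq\Rep(V_\Lambda^D)$ for some action of $D$ on a lattice VOA $V_\Lambda$.
\end{enumerate}
\end{theorem}

One can gauge $D$ in two steps.
Gauging $\langle x\rangle$ gives a Dijkgraaf--Witten theory for the finite group $\Z/p\rtimes\Z/q$, and what remains to be gauged is a duality of order two.

\begin{corollary}\label{cor:163}
The Dijkgraaf--Witten theory of $\Z/2609\rtimes\Z/163$ has a gauging by $\Z/2$ which is not the Chern--Simons theory of any compact Lie group at any non-degenerate level.
The same holds with $2609$ replaced by any prime in a set of positive density.
\end{corollary}

The second expectation fails for a simpler reason, and does so for almost all primes.
Call $n$ \emph{admissible} if $n=\ell q$ for primes $\ell\equiv1$ mod $4$ and $q\equiv3$ mod $4$ with $q\equiv1$ mod $\ell$.

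\begin{theorem}\label{thm:cyclic}
Let $n$ be admissible and let $p\equiv-1$ mod $n$.
Every gauging $\cC$ of $\cC(A)$ by $\langle x\rangle$ is a Chern--Simons category, with gauge group $U(1)^{\varphi(n)}\rtimes\Z/n$.
But $\cC$ has no split datum, and it is not the representation category of any finite orbifold of a chiral WZW model.

The primes $p$ for which $p+1$ has an admissible divisor have density one.
\end{theorem}

The smallest example is $n=55$, $p=109$.

\begin{remark*}
Definition~\ref{def:CS} does not say which gauging belongs to which level.
This makes the negative statements stronger.
For the positive ones, we construct a level $k\in H^4(B(T\rtimes F),\Z)$ that has the required datum.
The gaugings in question form a torsor over $H^3(F,U(1))=H^4(BF,\Z)$, which is the group of Dijkgraaf--Witten terms that can be added to $k$.
Statement (iv) is independent of any such convention.
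\end{remark*}

The counterexamples to the first expectation proposed by Hong, Rowell and Wang \cite{HRW} come from the $E_6$ and Haagerup subfactors.
They were compared there with finite, toral and connected semisimple gauge groups.
A VOA for the Haagerup example has recently been constructed \cite{Hu,DJX}.
Our examples are of a different nature.
By \cite{ENO10,GNN}, the categories of Theorem~\ref{thm:dihedral} are Drinfeld centers of dihedral extensions of $\mathrm{Vec}_{\Z/p}$, whose simple objects all have dimension $1$ or $\sqrt p$.

For ordinary Tambara--Yamagami categories, the Drinfeld centers were realized by lattice orbifolds in \cite{Bi,EG23}.
Twisted doubles of finite groups were realized in \cite{EG22}, and orbifolds of pointed VOAs are studied in \cite{GR}.
From this circle of ideas we borrow the use of a holomorphic factor to adjust a class in $H^3(F,U(1))$.
The symmetries of abelian Chern--Simons theories are studied in \cite{DG}.

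Our number theory is classical.
The class group modulo squares as an obstruction for forms appears in \cite[Ch.\,IV]{MH}.
Trace form lattices, and reciprocity obstructions for their isometries, appear in the work of Bayer-Fluckiger \cite{BF}.
The point here is that these obstructions survive every change of gauge group.

\section{Chern--Simons categories}\label{sec:CS}

\subsection{Groups and vertex algebras}

Let $G$ be a compact Lie group, and let $k\in H^4(BG,\Z)$ induce a non-degenerate form on its Lie algebra.
The identity component is
\[
G_0=(G_1\times\ldots\times G_r\times T)/Z,
\]
where the $G_i$ are simple and simply connected, $T$ is the identity component of the center of $G_0$, and $Z$ is finite.
The level restricts to integers $k_i$, and to an even form on $L=\pi_1(T)$.
By the description of $H^4(BG_0,\Z)$ and the computation of conformal spins in \cite{H}, the elements of $Z$ give invertible objects of $\cP$ with trivial twists.
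The theory for $G_0$ is $\cP/Z$.
The group $F=\pi_0(G)$ acts on everything by conjugation, and the theory for $G$ is obtained by gauging it \cite{MS,DW}.
We use nothing else about Chern--Simons theory.

Cosets are described in \cite{MS} by a finite central quotient of $G\times H$ at level $(k,-k')$, with $k$ and $k'$ positive.
Their data are split, also after gauging a finite group that acts on $G$ and on $H$.

Now let $V$ be a chiral WZW model, and let $F$ be a finite group of automorphisms of~$V$.
By definition, $V$ is a simple current extension of the sub-VOA generated by some Lie algebra $\g\subset V_1$.
The sub-VOA generated by all of $V_1$ is the sum of the simple currents in a subgroup, so $V$ is a simple current extension of that one too.
We may therefore take $\g=V_1$, which is $F$-invariant.

It follows that $V$ is a finite simple current extension of an $F$-invariant product of affine VOAs and a lattice VOA, and so $\Rep(V)=\cP/Z$.
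The functor $\Phi$ is induction of modules, which commutes with twisting by automorphisms.
The orbifold $V^F$ is strongly rational (\cite{CM} for solvable $F$, \cite{Ri} in general), and $\Rep(V^F)$ is the equivariantization of the crossed category of twisted $V$-modules \cite{Ki,McR}.
Since $L$ is positive definite, we obtain:

\begin{lemma}\label{lem:orbifold}
$\Rep(V^F)$ is a Chern--Simons category with a split datum.
\end{lemma}

\subsection{Facts about modular categories}

Dimensions are Frobenius--Perron dimensions.
Write $\Inv(\cX)$ for the group of invertible objects of $\cX$, and $\cX_\ad$ for the fusion subcategory generated by the objects $X\otimes X^*$, with $X$ simple.
We need the following facts about a modular category $\cX$.

\begin{enumerate}
\item[(M1)] The centralizer of $\Inv(\cX)$ is $\cX_\ad$, and $\dim\cX=|\Inv(\cX)|\dim\cX_\ad$ \cite{GN}.
\item[(M2)] We have $\dim(\cP/Z)=\dim\cP/|Z|^2$.
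The functor $\Phi$ is braided, and every simple object of $\cP/Z$ is a summand of some $\Phi(X)$.
For $X$ simple, the simple summands of $\Phi(X)$ all have the same dimension, and the unit is one of them if and only if $X\in Z$ \cite[\S4]{DGNO}.
\item[(M3)] All maximal Tannakian subcategories of $\cX$ have the same dimension.
This follows from the uniqueness of the core \cite[Thm.\,5.10]{DGNO}.
If $\cX$ is a gauging of $\cB$ by $F$, then $\Rep(F)$ is maximal if and only if $\cB$ has no non-trivial $F$-stable Tannakian subcategory.
\item[(M4)] If $\dim\cX$ is an integer, then so is the dimension of every fusion subcategory \cite[Prop.\,8.27]{ENO05}.
\end{enumerate}

The pairs $(\g,k)$ with $k>0$ for which $\dim\cC(\g,k)$ is an integer are known \cite{NR,GS}.
Here they are, together with the dimensions that occur among the simple objects of the adjoint subcategory:
\[
\begin{array}{l|l}
A_m,\ D_m,\ E_6,\ E_7,\ E_8\ \text{ at level }1 & 1\\
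B_m\text{ at level }1;\quad A_1\text{ and }E_8\text{ at level }2 & 1\\
\mathfrak{so}(N)\text{ at level }2\ (N\ge5);\quad A_1\text{ at level }4;\quad C_4\text{ at level }1 & 1,\,2\\
A_2\text{ at level }3 & 1,\,3
\end{array}
\]
We use this list only through the following consequence.

\begin{lemma}\label{lem:list}
If $\dim\cC(\g,k)$ is an integer, then every simple object of $\cC(\g,k)_\ad$ has dimension $1$, $2$ or $3$.
\end{lemma}

\section{Gaugings of $\cC(A)$}

We treat Theorems \ref{thm:dihedral} and \ref{thm:cyclic} together.
Let $\Gamma=\langle x,s\rangle$ in the first case, and $\Gamma=\langle x\rangle$ in the second.
In both cases $A$ is a simple $\Gamma$-module of order $p^2$, and $g-1$ is invertible on $A$ for every $1\neq g\in\langle x\rangle$.
Note also that $p>n$.

The orders of $A$ and $\Gamma$ are coprime, so $H^2(\Gamma,A)=H^3(\Gamma,A)=0$.
Moreover, $H^4(\Gamma,U(1))=0$ and $H^3(\Gamma,U(1))\cong\Z/|\Gamma|$.
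By \cite[Thms.\,1.3 and 7.12]{ENO10}, the $\Gamma$-crossed braided extensions of $\cC(A)$ with the given action on $A$ exist, and form a torsor over $H^3(\Gamma,U(1))$.

Fix one of them, $\cD=\bigoplus_{g\in\Gamma}\cD_g$, and let $\cC$ be its equivariantization.
For a normal subgroup $N\subset\Gamma$, let $\cC_N$ be the $N$-equivariantization of $\bigoplus_{g\in N}\cD_g$.
This is the modular category obtained from $\cC$ by condensing $\Rep(\Gamma/N)$.
Thus $\cC_\Gamma=\cC$ and $\cC_1=\cC(A)$.

\begin{lemma}\label{lem:dims}
Let $N\ne1$, and let $m:=|N\cap\langle x\rangle|$, so that $m>1$.
Every simple object of $\cC_N$ outside $\Rep(N)$ has dimension at least $m$.
Moreover, $(\cC_N)_\ad$ contains a simple object whose dimension is a multiple of $m$.
\end{lemma}

\begin{proof}
Viewed in $\cD$, a simple object of $\cC_N$ is a multiple of the sum over an $N$-orbit of simple objects.
The orbit $\{0\}\subset A$ accounts for $\Rep(N)$.
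The other orbits in $A$ have size divisible by $m$.
An orbit that lies over the reflections has at least $q=m$ elements.

Finally, let $Y\in\cD_g$ be simple, with $1\ne g\in\langle x\rangle$.
The crossed braiding gives $a\otimes Y\cong Y\otimes a\cong g(a)\otimes Y$ for all $a\in A$.
So $Y$ is fixed by $(g-1)A=A$.
Hence $Y\otimes Y^*$ contains every $a\in A$, and $\dim Y\ge p>m$.
This proves the first claim.

In particular, all invertible objects of $\cC_N$ lie in $\Rep(N)$.
A simple object supported on a non-zero orbit in $A$ centralizes $\Rep(N)$, so by (M1) it lies in $(\cC_N)_\ad$.
Its dimension is a multiple of $m$.
\end{proof}

\begin{lemma}\label{lem:tannakian}
Every Tannakian subcategory of $\cC$ is contained in $\Rep(\Gamma)$.
\end{lemma}

\begin{proof}
Since $A$ is simple and non-degenerate, it has no non-zero invariant isotropic subgroup.
By (M3), every Tannakian subcategory of $\cC$ therefore has dimension at most $|\Gamma|\le2n$.
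By Lemma~\ref{lem:dims}, a simple object outside $\Rep(\Gamma)$ would contribute at least $n^2>2n$.
\end{proof}

\section{The possible gauge groups}

In this section, we assume that $\cC$ is a Chern--Simons category, with a datum as in Definition~\ref{def:datum}.
Let $I:=\Inv(\cP)$, and let $Z^\perp\subset I$ be the subgroup of those elements that centralize $Z$.

\begin{proposition}\label{prop:reduction}
There is an isomorphism $F\cong\Gamma$ under which the following hold.
The simple objects of $\cP_\ad$ are invertible and form a subgroup $R\subset Z$, and there are isomorphisms of $\Gamma$-modules
\[
Z^\perp/Z\,\cong\,A,\qquad\quad I/Z^\perp\,\cong\,\Hom(Z/R,U(1)).
\]
\end{proposition}

\begin{proof}
The Tannakian subcategory $\Rep(F)\subset\cC$ lies in $\Rep(\Gamma)$ by Lemma~\ref{lem:tannakian}.
So $F\cong\Gamma/N$ for some normal subgroup $N$, and $\cP/Z\simeq\cC_N$.
In particular $\dim\cP=|Z|^2|N|^2p^2$ is an integer.
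By (M4), Lemma~\ref{lem:list} applies to each factor $\cX_i:=\cC(\g_i,k_i)$.
The simple objects of $\cP_\ad=\boxtimes_i(\cX_i)_\ad$ thus have dimensions of the form $2^a3^b$.
Note that $\cP_\ad\subset\cP_Z$ by (M1).

We first show that $N=1$.
If $Y$ is a summand of $\Phi(X)$, with $X$ simple, then $Y\otimes Y^*$ is a summand of $\Phi(X\otimes X^*)$.
Hence every simple object of $(\cP/Z)_\ad$ is a summand of $\Phi(X)$ for some simple $X\in\cP_\ad$.
By (M2), its dimension is $2^a3^b$ divided by an integer.
If $N\neq1$, this contradicts Lemma~\ref{lem:dims}, because $m>1$ is prime to $6$.
So $F\cong\Gamma$ and $\cP/Z\simeq\cC(A)$, with $F$ acting on $A$ in the given way.

Next, let $A_i\subset A$ be the subgroup formed by the simple summands of the objects $\Phi(X)$, for $X\in(\cX_i)_\ad$.
Since $\Phi$ is braided and equivariant, the $A_i$ are mutually orthogonal and are permuted by $\Gamma$.
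Their sum is an invariant subgroup, so it is $0$ or $A$.

Suppose that it is $A$.
Then each $A_i$ is non-degenerate and the sum is direct, so at most two of the $A_i$ are non-zero.
As $x$ has odd order, it fixes every index $i$ with $A_i\ne0$.
It acts on that $\g_i$ by an outer automorphism whose order divides both $6$ and $n$, hence trivially.
For $X\in(\cX_i)_\ad$ simple, $x$ therefore permutes the simple summands of $\Phi(X)$.
There are at most three of them, so $x$ fixes them all.
Thus $x$ acts trivially on $A_i\neq0$, which is impossible.

So all the $A_i$ are zero.
By (M2), every simple object of $\cP_\ad$ lies in $Z$, and these objects form a subgroup $R$.
By (M1), $R$ is the radical of the bilinear form on $I$.
This gives the second isomorphism.
It also gives
\[
|Z^\perp/Z|\,=\,\frac{|I|\,|R|}{|Z|^2}\,=\,\frac{\dim\cP}{|Z|^2}\,=\,|A|.
\]
The functor $\Phi$ induces an equivariant injection $Z^\perp/Z\to A$, which must then be an isomorphism.
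\end{proof}

\section{The ideal of a Chern--Simons datum}

Let $S:=\Z[\zeta,1/n]$. It is \'etale over $\Z[1/n]$, and it is a direct factor of the group ring $\Z[1/n][\langle x\rangle]$, via $x\mapsto\zeta$.
The functor
\[
M\,\mapsto\,M^\natural:=M\otimes_{\Z[\langle x\rangle]}S
\]
is therefore exact.
For a finite $\Gamma$-module $M$, let $\fo(M)\subset S$ be the product of the annihilators of the composition factors of the $S$-module $M^\natural$.
This ideal is multiplicative in short exact sequences, and it satisfies
\[
\fo\big(\Hom(M,U(1))\big)=\overline{\fo(M)},\qquad\quad\fo(A)=\p S.
\]
When $\Gamma$ is dihedral, $s$ acts conjugate-linearly on $M^\natural$, and so $\fo(M)=\overline{\fo(M)}$.

\begin{lemma}\label{lem:lattice}
Let $L$ be a non-degenerate integral lattice with an action of $\Gamma$. Then
\[
\fo(L^*/L)=d\,\mathfrak e\,\bar{\mathfrak e}
\]
for some $d\in K^\times$ and some fractional ideal $\mathfrak e$ of $S$.
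If $\Gamma$ is dihedral, we may take $\mathfrak e=\bar{\mathfrak e}$.
If $L\otimes\Q$ is an orthogonal sum of invariant definite subspaces, we may in addition take $d$ to be totally positive.
\end{lemma}

\begin{proof}
The projective $S$-module $L^\natural$ is an orthogonal summand of $L[1/n]$.
The restriction of the form to it is $\Tr_{\Q(\zeta)/\Q}\circ h$, for a unique hermitian form $h$.
Since $S$ is \'etale over $\Z[1/n]$, the module $(L^*)^\natural$ is the dual of $L^\natural$ with respect to $h$.

Write the top exterior power of $L^\natural$ as $\mathfrak e\cdot v$, and let $d:=(\det h)(v,v)\in K^\times$.
The top exterior power of the dual is $d^{-1}\bar{\mathfrak e}^{-1}\cdot v$.
The formula follows by comparing the two.

If $\Gamma$ is dihedral, then $s$ acts on the line $\Q(\zeta)\cdot v$ as a conjugate-linear involution.
We may choose $v$ to be fixed by it, and then $\mathfrak e=\bar{\mathfrak e}$.

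Under the last hypothesis, $h$ is the sum of a totally positive and a totally negative definite form.
So $d$ has the same sign at all real places, and we replace it by $-d$ if necessary.
\end{proof}

\begin{proposition}\label{prop:obstruction}
If $\cC$ is a Chern--Simons category, then
\[
\p S=d\,\mathfrak f\,\bar{\mathfrak f}
\]
for some $d\in K^\times$ and some fractional ideal $\mathfrak f$ of $S$.
If $\Gamma$ is dihedral, we may take $\mathfrak f=\bar{\mathfrak f}$.
If the datum is split, we may in addition take $d$ to be totally positive.
\end{proposition}

\begin{proof}
Apply $\fo$ to the filtration $0\subset R\subset Z\subset Z^\perp\subset I$.
By Proposition~\ref{prop:reduction},
\begin{equation}\label{eq:filtration}
\fo(I)\,=\,\fo(R)\cdot\fo(Z/R)\cdot\p S\cdot\overline{\fo(Z/R)}.
\end{equation}
On the other hand, $I=L^*/L\oplus\bigoplus_i\Inv(\cX_i)$.

Each of the modules $R$ and $\bigoplus_i\Inv(\cX_i)$ has the form $\bigoplus_iM_i$, where $\langle x\rangle$ permutes the summands.
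The stabilizer of $i$ in $\langle x\rangle$ acts trivially on $M_i$, because its order is prime to that of $\mathrm{Out}(\g_i)$.
An orbit with non-trivial stabilizer is killed by $(-)^\natural$.
A free orbit contributes $M_i\otimes S$, whose ideal is generated by the integer $|M_i|$.
So the ideals of both modules are generated by positive integers.

By \eqref{eq:filtration}, the ideals $\p S\cdot\fo(Z/R)\,\overline{\fo(Z/R)}$ and $\fo(L^*/L)$ therefore differ by a positive rational factor.
Now use Lemma~\ref{lem:lattice}.
\end{proof}

\section{Lattices and orbifolds}

We turn to the constructions.
We freely use two facts from \cite{Ni}.
Even overlattices of $L$ correspond to isotropic subgroups of $L^*/L$, and every finite abelian group with a non-degenerate quadratic form is the discriminant form of a positive definite even lattice.

\subsection{Levels}

\begin{lemma}\label{lem:lift}
Let $L$ be an even lattice with an action of $\Gamma$, such that $H^3(\Gamma,L^*)$ has no $2$-torsion.
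Let $T=(L\otimes\R)/L$.
Then the form on $L$ is the restriction of a class in $H^4(B(T\rtimes\Gamma),\Z)$.
If $L$ is positive definite, the action of $\Gamma$ lifts to the lattice VOA $V_L$.
\end{lemma}

\begin{proof}
Let $b$ be the bilinear form, and let $\kappa\in H^4(BT,\Z)^\Gamma$ be the class of $\frac12b(v,v)$.
In the Serre spectral sequence of $BT\to B(T\rtimes\Gamma)\to B\Gamma$, the only differentials that $\kappa$ can support land in $H^3(\Gamma,L^*)$ and in $H^5(\Gamma,\Z)=0$.
The fibration has a section, so the fundamental class of $BT=K(L,2)$ extends to a class $u\in H^2(B(T\rtimes\Gamma),L)$ with local coefficients.
The class $b(u\cup u)$ restricts to $2\kappa$.
Hence $d_3\kappa$ is $2$-torsion, and therefore zero.

An extension of $\Gamma$ by $\Hom(L,\pm1)$ acts on $V_L$ \cite[\S5.4]{FLM}, and so does its pushout to $\Hom(L,U(1))$.
The class of that pushout in $H^2(\Gamma,\Hom(L,U(1)))\cong H^3(\Gamma,L^*)$ is $2$-torsion.
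So the pushout splits.
\end{proof}

\subsection{The dihedral case}

\begin{proposition}\label{prop:dihedral lattice}
In the setting of Theorem~\ref{thm:dihedral}, suppose that $\p=a\,\mathfrak c^2$ for some $a\in K^\times$ and some fractional ideal $\mathfrak c$.
Then there is an even lattice $L$ with a faithful action of $D$, such that $L^*/L\cong A$ equivariantly and $H^3(D,L^*)$ has no $2$-torsion.
If $a$ is totally positive, then $L$ may be taken to be positive definite.
\end{proposition}

\begin{proof}
Let $\mathfrak q$ be the prime of $K$ above $q$, and lift $t$ to a unit of $\cO_{K,\p}=\Z_p$.
We prescribe ternary bilinear spaces of determinant $a$ over the completions of $K$.
At $\p$, take $\langle pt,1,a/pt\rangle$.
At all other places except $\mathfrak q$, take $\langle1,1,a\rangle$.
At $\mathfrak q$, take the space whose Hasse invariant makes the product formula hold; both values occur in dimension three.
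By \cite[72:1]{OM}, these are the completions of a space $(U,\beta)$ over $K$.

The valuation of $a$ is odd at $\p$ and even at all other primes.
By \cite[81:14]{OM}, $U$ therefore contains an integral $\cO_K$-lattice $J$ which is self-dual away from $\p$ and $\mathfrak q$, and whose completion at $\p$ is the orthogonal sum of $\langle pt\rangle$ and a self-dual lattice.

Extend $\beta$ to a hermitian form $h$ on $L_1:=J\otimes_{\cO_K}\Z[\zeta]$, and give $L_1$ the form $\Tr_{\Q(\zeta)/\Q}\circ h$.
This form is even, since $h(v,v)\in\cO_K$.
It is positive definite if $a$ is totally positive.
The group $D$ acts faithfully, through multiplication by $\zeta$ and conjugation.
As $\Q(\zeta)$ is unramified away from $q$, the discriminant form of $L_1$ is the sum of \eqref{eq:A} and a $q$-group.

It remains to remove the $q$-group.
Let $L_2\supset L_1$ be maximal among invariant even overlattices of $q$-power index.
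The $q$-part $E$ of $L_2^*/L_2$ then has no non-zero invariant isotropic subgroup.
The operator $x-1$ is nilpotent on $E$.
If it were non-zero, then the last non-zero term of the sequence $(x-1)^jE$ would lie in both $E^x$ and $(x-1)E=(E^x)^\perp$.
It would thus be invariant and isotropic.
So $x$ acts trivially, and $E$ is the orthogonal sum of the eigenspaces $E_\pm$ of $s$.

Write $\theta$ for the quadratic form on $E$.
Choose positive definite even lattices $N_1$ and $N_2$ with discriminant forms
\[
(E_-,-\tfrac12\theta)\qquad\text{and}\qquad(E_+,-\theta)\oplus(E_-,\theta).
\]
Let $x$ act trivially on $N_1\oplus N_1\oplus N_2$, and let $s$ exchange the two copies of $N_1$ and fix $N_2$.
The discriminant form of $N_1\oplus N_1$ consists of two copies of $(E_-,-\theta)$, on which $s$ acts by $+1$ and by $-1$.
So the $q$-part of the discriminant form of $L_2\oplus N_1\oplus N_1\oplus N_2$ is, equivariantly, the sum of a form and its negative.
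Gluing along the diagonal gives an even lattice $L$ with $L^*/L\cong A$.

Finally, $\Z[\zeta]=\cO_K\zeta\oplus\cO_K\zeta^{-1}$, because $\zeta+\zeta^{-1}$ is a unit.
Therefore $L_1\oplus N_1\oplus N_1\oplus N_2$ is a permutation module for $\langle s\rangle$.
It has odd index in $L^*$, so $H^3(\langle s\rangle,L^*)=0$.
Since $\langle s\rangle$ is a Sylow $2$-subgroup, $H^3(D,L^*)$ has no $2$-torsion.
\end{proof}

\begin{proposition}\label{prop:VOA}
If the lattice $L$ above is positive definite, then every gauging of $\cC(A)$ by $D$ is equivalent to $\Rep(V_\Lambda^D)$, where $\Lambda=L\oplus E_8^{\oplus j}$ for some $0\le j<2q$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:lift}, $D$ acts on $V_L$.
It induces the given action on the set $L^*/L=A$ of irreducible modules.
The twisted $V_L$-modules thus form one of our $2q$ crossed extensions of $\cC(A)$ \cite{CM,McR}.

Let $D$ act on $V_{E_8}$ through $D\subset SO(3)\subset SU(3)\subset E_8$, where $SU(3)$ is a root subgroup.
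This VOA is holomorphic, so its twisted modules form a category $\mathrm{Vec}_D^\omega$, for some $\omega\in H^3(D,U(1))$ \cite{Ki,GR}.
The elements $x$ and $s$ are conjugate to $\exp(2\pi i\alpha/e)$, where $\alpha$ is a coroot and $e$ is $q$ and $2$, respectively.
The corresponding twisted modules have weights
\[
\tfrac12\|\lambda\pm\alpha/e\|^2\,\in\,\tfrac1{e^2}+\tfrac1e\Z\qquad(\lambda\in E_8).
\]
This means that $\omega$ restricts to a generator of $H^3(\Z/e,U(1))$ in both cases \cite{EMS}.
So $\omega$ generates $H^3(D,U(1))\cong\Z/2q$.

An irreducible $g$-twisted module of a tensor product is a tensor product of $g$-twisted modules.
Tensoring with $V_{E_8}$ therefore multiplies the associator of the crossed extension by $\omega$, which is the action of $\omega$ on the torsor.
As $j$ varies, we obtain all $2q$ extensions.
\end{proof}

\subsection{The cyclic case}

When $n$ is admissible, it is not a prime power, and $\Q(\zeta)/K$ is unramified at all finite primes \cite[Prop.\,2.15]{Wa}.

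\begin{proposition}\label{prop:cyclic lattice}
In the setting of Theorem~\ref{thm:cyclic}, there is an even lattice $L$ of rank $\varphi(n)$, with an action of $\langle x\rangle$, such that $L^*/L\cong A$ equivariantly.
\end{proposition}

\begin{proof}
Let $\mathfrak d$ be the different of $K$. It also generates the different of $\Q(\zeta)$.
The norm map $\Cl(\Q(\zeta))\to\Cl(K)$ is onto, since the extension is ramified at infinity \cite[Thm.\,10.1]{Wa}.
So we may write $\p\mathfrak d^{-1}=a\,\mathrm N(\mathfrak b)$, for some $a\in K^\times$ and some fractional ideal $\mathfrak b$ of $\Z[\zeta]$.

Let $L=\mathfrak b$, with the form $\Tr_{\Q(\zeta)/\Q}(av\bar w)$.
It is even because $av\bar v\in\mathfrak d^{-1}$, and its dual is $\p^{-1}\mathfrak b$.
The discriminant form is thus a one-dimensional hermitian space over $\Z[\zeta]/\p\Z[\zeta]=\F_{p^2}$.
Any two such spaces are isometric.
\end{proof}

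\section{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:dihedral}]
Suppose that $\cC$ is a Chern--Simons category.
By Proposition~\ref{prop:obstruction}, $\p S=d\,\mathfrak f^2$ with $\mathfrak f=\bar{\mathfrak f}$.
Since $S$ is unramified over $\cO_K[1/q]$, the ideal $\mathfrak f$ is extended from that ring.
So $\p=d\,\mathfrak c^2\mathfrak q^j$ as ideals of $K$, for some $\mathfrak c$ and $j$.
The prime $\mathfrak q$ is generated by the totally positive element $2-\zeta-\zeta^{-1}$.
Hence $\p$ is a square in $\Cl(K)$.
If the datum is split, then $d$ is totally positive, and $\p$ is a square in $\Cl^+(K)$.
This proves one half of (a), and (ii)$\,\Rightarrow\,$(i).

Conversely, let $\p$ be a square in $\Cl(K)$.
Proposition~\ref{prop:dihedral lattice} and Lemma~\ref{lem:lift} give a level for $T\rtimes D$ whose datum has $\cP/Z=\cC(A)$ and $F=D$, acting in the given way.
This proves the other half of (a).

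Propositions \ref{prop:dihedral lattice} and \ref{prop:VOA} give (i)$\,\Rightarrow\,$(iv).
A lattice VOA is the chiral WZW model of a torus, so (iv)$\,\Rightarrow\,$(iii).
Finally, (iii)$\,\Rightarrow\,$(ii) is Lemma~\ref{lem:orbifold}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
The first assertion follows from Proposition~\ref{prop:cyclic lattice} and Lemma~\ref{lem:lift}, as $n$ is odd.

Since $\Q(\zeta)/K$ is unramified at all finite primes, we have an Artin map
\[
\chi:\Cl^+(K)\to\mathrm{Gal}(\Q(\zeta)/K)=\{\pm1\}.
\]
It is trivial on norms. It sends $\p$ to $-1$, because $p\equiv-1$ mod $n$.

We claim that $\chi$ is trivial on the primes that divide $n$.
The primes above $q$ split in $\Q(\zeta)/K$ if and only if $-1$ is not a power of $q$ modulo $\ell$, and this holds because $q\equiv1$ mod $\ell$.
Similarly, the primes above $\ell$ split if and only if $-1$ is not a power of $\ell$ modulo $q$.
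This holds because $\ell$ is a square modulo $q$, by quadratic reciprocity, whereas $-1$ is not.

If $\cC$ had a split datum, then by Proposition~\ref{prop:obstruction} the ideal $\p$ would be the product of a totally positive element, a norm, and powers of primes dividing $n$.
We would get $\chi(\p)=1$, a contradiction.
The statement about orbifolds now follows from Lemma~\ref{lem:orbifold}.

It remains to compute the density.
By Dirichlet's theorem, the conditions $q'\mid p+1$, for finitely many distinct primes $q'$, are independent and have densities $1/(q'-1)$.
So if $\Sigma$ is a set of primes whose reciprocals have divergent sum, then $p+1$ has a divisor in $\Sigma$ for almost all $p$, and finite subsets of $\Sigma$ already account for a density arbitrarily close to one.
Apply this first to the primes $\ell\equiv1$ mod $4$.
Then apply it, for each of the finitely many $\ell$ so obtained, to the primes $q$ for which $\ell q$ is admissible.
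\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:163}]
The polynomial $f=X^4-X^3-7X^2+2X+9$ is irreducible, has four real roots $r_i$, and has discriminant $163^2$.
Its resolvent cubic, whose roots are $r_1r_2+r_3r_4$ and its conjugates, is
\[
Y^3+7Y^2-38Y-265,
\]
which is also irreducible.
The splitting field $H$ of $f$ is thus a totally real field with Galois group $A_4$, ramified only at $163$.
Its cubic subfield is the cubic subfield of $K=\Q(\zeta_{163}+\zeta_{163}^{-1})$.
The inertia groups at $163$ are cyclic and surject onto $\Z/3$, so they have order three.
It follows that $HK/K$ is an everywhere unramified extension with group $(\Z/2)^2$.
If $p\equiv1$ mod $163$ and $f$ does not split completely modulo $p$, then $\p$ is therefore not a square in $\Cl(K)$.
By Chebotarev's theorem, this happens for three quarters of those primes.

Now take $p=2609=16\cdot163+1$.
The resolvent has the root $y=539$ modulo $p$, and
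\[
(r_1+r_2-r_3-r_4)^2\,=\,4y+29\,=\,2185\,=\,5\cdot19\cdot23.
\]
By quadratic reciprocity, $5$ and $19$ are squares modulo $2609$, and $23$ is not.
So $f$ does not split.

Finally, $x$ preserves an isotropic line in $A$.
So $\cC_{\langle x\rangle}$ contains the Lagrangian subcategory $\Rep(\Z/p\rtimes\Z/q)$, and is a Dijkgraaf--Witten theory for that group \cite{DGNO}.
Varying $\cD$ in its torsor, we can arrange that it is the untwisted one: the restriction $H^3(D,U(1))\to H^3(\langle x\rangle,U(1))$ is onto, and every class in $H^3(\Z/p\rtimes\Z/q,U(1))$ that vanishes on $\Z/p$ is inflated from $\Z/q$.
The category $\cC$ is a gauging of $\cC_{\langle x\rangle}$ by $\Z/2$, and Theorem~\ref{thm:dihedral}(a) applies.
\end{proof}

\begin{remark*}
The norm $\Cl(\Q(\zeta_q))\to\Cl^+(K)$ is onto, and $\Q(\zeta_q)$ has odd class number for $q\le23$ \cite{Wa}.
For $5\le q\le23$, all the categories of Theorem~\ref{thm:dihedral} are therefore realized by lattice orbifolds.

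For $q=29$ we have $\Cl(K)=0$ and $\Cl(\Q(\zeta_{29}))\cong(\Z/2)^3$ \cite{Wa,Sc}, so all of them are Chern--Simons categories.
The Hilbert class field of $\Q(\zeta_{29})$ is abelian over $K$, and its inertia field at $29$ shows that $\Cl^+(K)\cong(\Z/2)^3$, via the norm.
Condition (i) thus holds if and only if $\Z[\zeta_{29}]$ has an element of norm $p$.
There is none for $p=59$; this is the negative answer to Noether's problem for $\Z/59$ \cite{Le,Pl}.
\end{remark*}

\section{Conclusion}

Among the gaugings of abelian theories by finite groups, we have separated three classes:
\[
\big\{\text{orbifolds of chiral WZW models}\big\}
\,\subsetneq\,
\big\{\text{Chern--Simons categories}\big\}
\,\subsetneq\,
\big\{\text{all gaugings}\big\}.
\]
For the dihedral symmetries considered here, membership in the first two classes is decided by the narrow class group and by the class group.
In particular, the question of \cite{H} about disconnected gauge groups cannot be answered at all levels by orbifolds of chiral WZW models, even if one is willing to change the group.

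We have not shown that the categories of Corollary~\ref{cor:163} and Theorem~\ref{thm:cyclic} have no VOA at all.
Our argument does not cover extensions other than simple current extensions, nor iterated orbifolds that use automorphisms which only appear along the way.
It does show that the conjecture that every unitary modular category comes from a rational VOA is incompatible with the conjecture of \cite{MS} that every rational VOA comes from Chern--Simons theory.
If the former is true, then there is a rational VOA with fusion group $\F_{109^2}$, and with an automorphism that acts on its irreducible modules by an element of order $55$.
That VOA cannot be a lattice VOA, nor any other chiral WZW model.
We do not know how to construct it.

\end{document}
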